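\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,times,amsmath,amsthm,amssymb}

\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\spl}{\mathrm{spl}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frt}{\mathfrak{t}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
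\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}

\begin{document}

\title{A Hodge decomposition for classifying stacks over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hodge filtration on the de Rham cohomology of the classifying stack of a reductive group scheme splits, canonically and multiplicatively, over every base ring. In particular, the Hodge--de Rham spectral sequence degenerates over $\Z$, torsion included. In characteristic $p$, we obtain such a splitting for the quotient stack of any ordinary variety by a reductive group.
\end{abstract}

\maketitle

Let $G$ be a reductive group scheme over a commutative ring $R$, with Lie algebra $\frg$. The Hodge cohomology of the classifying stack $BG$ is the cohomology of $G$ with coefficients in polynomial functions on $\frg$. This is due to Bott \cite{Bott} in characteristic $0$, and to Totaro \cite[Corollary 2.2]{Totaro} in general. The Hodge--de Rham spectral sequence therefore reads
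\begin{equation}
\label{eq:ss}\tag{*}
E_1^{i,j} = H^j(BG,\Omega^i) = H^{j-i}(G,\Sym^i \frg^*) \Rightarrow H^{i+j}_\dR(BG/R).
\end{equation}
If $R$ contains $\Q$, only the terms with $i=j$ are non-zero, and one recovers the Chern--Weil isomorphism. Over $\Z$, the other terms do not vanish at the torsion primes of $G$, and few of them have been computed.

The problem of whether \eqref{eq:ss} always degenerates originates in \cite{Totaro}. Totaro proved degeneration over $\Z_{(p)}$ when $p$ is not a torsion prime, and for $\mathrm{SO}(n)$ over fields of characteristic $2$. Further groups in characteristic $2$ were treated by Primozic \cite{Primozic} and by Kubrak and Scavia \cite{KS}. Kubrak and Prikhodko \cite[Theorem 1.3.23]{KP} handled total degrees below $p$ in characteristic $p$. Petrov \cite{Petrov} then proved degeneration for all reductive groups over perfect fields, by showing that $BG$ is Frobenius split and that this splits the conjugate filtration. The passage from the conjugate filtration to the Hodge filtration is a count of dimensions. It needs a field, and it does not compare the two cohomology rings. To our knowledge, both the integral problem and the multiplicative one have remained open. We settle them here:

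\begin{theorem*}
Let $G$ be a reductive group scheme over a ring $R$. There is an isomorphism of graded rings
\[ H^*_\dR(BG/R) \simeq \bigoplus_{i \geq 0} H^{*-2i}(G,\Sym^i \frg^*) \]
which splits the Hodge filtration and is functorial in $G$ and $R$. In particular, \eqref{eq:ss} degenerates at $E_1$. There is a similar decomposition for the quotient stack $[X/G]$ of a smooth proper $G$-scheme $X$ in either of the following cases:
\begin{enumerate}
\item The Hodge numbers $h^{i,j}$ of the fibres of $X$ vanish for $i \neq j$.
\item $R$ is a perfect field of characteristic $p$, and $X$ is ordinary.
\end{enumerate}
\end{theorem*}

The decompositions exist at the level of $E_\infty$-algebras, and $G$ need not be connected or split; see Theorems \ref{thm:main} and \ref{thm:ordinary}. No lift modulo $p^2$ and no Frobenius splitting is assumed. As an application, we express the mod $p$ \'etale motivic cohomology of $BG$ in characteristic $p$ in terms of representation theory (Corollary \ref{cor:log}).

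The proof does not compute any of the higher cohomology groups of $G$. The weights of a maximal torus force the Hodge cohomology of suitable quotients by a Borel subgroup $B$ to lie on the diagonal $i=j$. For such stacks, the Hodge filtration has a functorial splitting, given by truncation. All terms of the \v{C}ech nerve of $BB \to BG$ are of this kind, so the splitting descends to $BG$. The weight argument is classical \cite[II.4.10]{Jantzen}, and Totaro \cite{Totaro} used it to compare the Hodge cohomology of a parabolic subgroup with that of its Levi quotient. Descent from objects with even cohomology is familiar from topological Hochschild homology \cite{BMS,HRW}. In case (2), truncation is replaced by the conjugate filtration, as in the theory of ordinary varieties of Bloch--Kato \cite{BK} and Illusie--Raynaud \cite{IR}.

\subsection*{Organisation of this note}
Section \ref{sec:review} recalls de Rham cohomology of smooth stacks and gives a criterion for the Hodge filtration to split. Section \ref{sec:borel} contains the weight calculations. The decomposition over an arbitrary ring is proved in \S \ref{ss:integral}, and the ordinary case in \S \ref{ss:ordinary}. We end with Example \ref{ex:supersingular}, which shows that some hypothesis on $X$ is needed, and with Question \ref{ques:bun}.

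\subsection*{Notation}
A \emph{stack} is a smooth quasi-compact algebraic stack over $R$ with affine diagonal. We call a smooth affine group scheme $G$ \emph{reductive} if its identity component $G^0$ is reductive in the sense of \cite{SGA3} and $G/G^0$ is finite \'etale. Differential forms and cotangent complexes are taken relative to $R$. We write $D(R)$ for the derived $\infty$-category, graded cohomologically. If $T$ is a split torus, a $T$-module is an $R$-module graded by the characters of $T$, and its \emph{weights} are the characters which occur.

\section{Review of de Rham cohomology for stacks}
\label{sec:review}

We fix definitions in \S \ref{ss:stacks}, following \cite{Totaro} and \cite[\S 1.1]{KP}. The splitting criterion is proved in \S \ref{ss:split}.

\subsection{The Hodge filtration}
\label{ss:stacks}

Let $\calF$ be a bounded below complex of \'etale sheaves on the category of smooth affine $R$-schemes. For a stack $\calX$, set
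\[ \R\Gamma(\calX,\calF) = \lim_{V \to \calX} \R\Gamma(V,\calF), \]
where $V$ runs over the smooth affine $R$-schemes with a map to $\calX$. A smooth surjection $\calY \to \calX$ has sections \'etale locally. Hence, if $\calY_\bullet$ is its \v{C}ech nerve, then
\begin{equation}
\label{eq:descent}\tag{**}
\R\Gamma(\calX,\calF) \simeq \Tot\, \R\Gamma(\calY_\bullet,\calF).
\end{equation}
Put $\Fil^i(\calX) = \R\Gamma(\calX,\Omega^{\geq i})$. Then $\Fil^0(\calX) = \R\Gamma_\dR(\calX/R)$, and $\Fil^\bullet(\calX)$ is a filtered $E_\infty$-algebra over $R$ with
\[ \Fil^i(\calX) \in D^{\geq i}(R) \qquad \text{and} \qquad \gr^i \Fil(\calX) \simeq \R\Gamma(\calX,\Omega^i)[-i]. \]
Taking $\calY$ affine in \eqref{eq:descent} shows that the groups $H^j(\calX,\Omega^i)$ commute with flat base change on $R$.

We will use one further result: flat descent for the cotangent complex gives a natural equivalence
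\[ \R\Gamma(\calX,\Omega^i) \simeq \R\Gamma(\calX,\wedge^i L_{\calX}), \]
where the right side is quasi-coherent cohomology \cite[\S 1.1]{KP}. If $H$ is a smooth affine group scheme with Lie algebra $\mathfrak{h}$, then $L_{BH} \simeq \mathfrak{h}^*[-1]$, so $\wedge^i L_{BH} \simeq \Sym^i(\mathfrak{h}^*)[-i]$. This identifies the $E_1$-page of \eqref{eq:ss}.

\subsection{A splitting criterion}
\label{ss:split}

Filtered and graded objects of $D(R)$ are indexed by $\N$, filtrations are decreasing, and tensor products are given by Day convolution.

\begin{construction}
\label{cons:trunc}
For a graded object $M$, let $\spl(M)$ be the filtered object with $\spl(M)^i = \bigoplus_{j \geq i} M^j$. The functors $\spl$ and $\gr$ are symmetric monoidal, and $\gr \circ \spl$ is the identity. The right adjoint of $\spl$ sends a filtered object $F$ to the graded object $(F^i)_i$.

The graded objects $M$ with $M^i \in D^{\leq 2i}(R)$ for all $i$ form a full subcategory which contains the unit and is closed under tensor products. The restriction of $\spl$ to this subcategory has the right adjoint
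\[ P(F) = (\tau^{\leq 2i} F^i)_i. \]
An adjunction whose left adjoint is symmetric monoidal passes to commutative algebra objects \cite[\S 7.3.2]{Lurie}. So, if $F$ is a filtered $E_\infty$-algebra, then $P(F)$ is a graded $E_\infty$-algebra, and the counit
\[ \epsilon_F: \spl(P(F)) \to F \]
is a map of filtered $E_\infty$-algebras, natural in $F$.
\end{construction}

\begin{definition}
Let $\calX$ be a stack.
\begin{enumerate}
\item A \emph{Hodge decomposition} for $\calX$ is an equivalence $\spl(\gr\, \Fil(\calX)) \simeq \Fil(\calX)$ of filtered $E_\infty$-algebras which induces the identity on associated graded objects.
\item We call $\calX$ \emph{pure} if $H^j(\calX,\Omega^i) = 0$ for $i \neq j$.
\item A \emph{pure cover} of $\calX$ is a smooth surjection $\calY \to \calX$ such that every term of its \v{C}ech nerve is a pure stack.
\end{enumerate}
\end{definition}

A Hodge decomposition gives a ring isomorphism $H^*_\dR(\calX/R) \simeq \bigoplus_i H^{*-i}(\calX,\Omega^i)$ which splits the Hodge filtration. It also forces the Hodge--de Rham spectral sequence to degenerate at $E_1$.

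\begin{lemma}
\label{lem:gr}
Let $\calX$ be a stack, let $M$ be a graded $E_\infty$-algebra, and let $f:\spl(M) \to \Fil(\calX)$ be a map of filtered $E_\infty$-algebras. If $\gr(f)$ is an equivalence, then so is $f$, and $f \circ \spl(\gr(f))^{-1}$ is a Hodge decomposition.
\end{lemma}
\begin{proof}
We have $M^i \simeq \R\Gamma(\calX,\Omega^i)[-i] \in D^{\geq i}(R)$. Thus the cone $K$ of $f$ satisfies $K^i \in D^{\geq i-1}(R)$ for all $i$. The transition maps of $K$ are equivalences since $\gr(K) = 0$. Hence $K = 0$.
\end{proof}

\begin{proposition}
\label{prop:criterion}
A pure cover $\calY \to \calX$ determines a Hodge decomposition for $\calX$, which is natural in the pair $(\calY \to \calX)$ and in the base ring.
\end{proposition}
\begin{proof}
Fix $n$, and let $F = \Fil(\calY_n)$. By purity, $\gr^i F$ is concentrated in degree $2i$, so $F^i/F^N \in D^{\geq 2i}(R)$ for all $N \geq i$. Since $F^N \in D^{\geq N}(R)$, taking $N = 2i$ gives $F^i \in D^{\geq 2i}(R)$. In particular $F^{i+1} \in D^{\geq 2i+2}(R)$, so $H^{2i}(F^i) \to H^{2i}(\gr^i F)$ is bijective. Therefore $\tau^{\leq 2i} F^i \to \gr^i F$ is an equivalence. This map is $\gr^i(\epsilon_F)$.

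Now set $M = \Tot\, P(\Fil(\calY_\bullet))$, and consider the composite
\[ f: \spl(M) \to \Tot\, \spl(P(\Fil(\calY_\bullet))) \xrightarrow{\ \epsilon\ } \Tot\, \Fil(\calY_\bullet) \simeq \Fil(\calX). \]
The functor $\gr$ commutes with limits. So $\gr(f)$ is the totalisation of the equivalences found above, and Lemma \ref{lem:gr} applies. Every step is natural.
\end{proof}

\section{Some facts about Borel subgroups}
\label{sec:borel}

In this section, $B = U \rtimes T$ is a Borel subgroup of a split connected reductive group over $R$. Here $U$ is the unipotent radical, $T$ is a split maximal torus, and $\frb$ and $\frt$ are the Lie algebras of $B$ and $T$. Fix a cocharacter $\lambda$ of $T$ which pairs negatively with the roots of $U$. We call a character of $T$ \emph{positive} or \emph{non-negative} if its pairing with $\lambda$ is so.

The conjugation action of $T$ on the augmentation ideal $I \subset \calO(U)$ has only positive weights. So does the kernel of $\Sym^a \frb^* \to \Sym^a \frt^*$, for each $a$.

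\begin{lemma}
\label{lem:weights}
Let $N$ be a $B$-module with non-negative weights. Then $\R\Gamma(B,N) \to \R\Gamma(T,N) = N^T$ is an equivalence.
\end{lemma}
\begin{proof}
Taking $T$-invariants is exact. Hence $\R\Gamma(B,N)$ is computed by the $T$-invariants in the normalised Hochschild complex of $U$ with coefficients in $N$; see \cite[I.4.16, I.6.7, I.6.9]{Jantzen}. The $n^{\mathrm{th}}$ term of that complex is $N \otimes I^{\otimes n}$, with the diagonal action of $T$. For $n > 0$ all its weights are positive, so it has no invariants.
\end{proof}

\begin{proposition}
\label{prop:borel}
Let $Y$ be a smooth separated quasi-compact $R$-scheme with an action of $B$. Assume that $T$ acts trivially on $H^c(Y,\Omega^b)$ for all $b$ and $c$. Then, for every $i$:
\begin{enumerate}
\item The pullback $\R\Gamma([Y/B],\Omega^i) \to \R\Gamma([Y/T],\Omega^i)$ is an equivalence.
\item The complex $\R\Gamma([Y/B],\Omega^i)$ has a finite filtration whose graded pieces are $\Sym^a(\frt^*) \otimes \R\Gamma(Y,\Omega^b)[-a]$ for $a+b = i$.
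\end{enumerate}
\end{proposition}
\begin{proof}
Let $\pi:[Y/B] \to BB$ be the projection, and put $K_b = \R\pi_* \Omega^b_\pi$. This is a bounded complex on $BB$ whose cohomology sheaves are the $B$-modules $H^c(Y,\Omega^b)$. The triangle $\pi^* L_{BB} \to L_{[Y/B]} \to \Omega^1_\pi$ induces a finite filtration on $\wedge^i L_{[Y/B]}$ with graded pieces $\pi^* \Sym^a(\frb^*)[-a] \otimes \Omega^b_\pi$ for $a+b=i$. There is a compatible filtration for $[Y/T]$. By the projection formula and flat base change, the map in (1) is given on graded pieces by the composites
\[ \R\Gamma(B,\Sym^a(\frb^*) \otimes K_b)[-a] \to \R\Gamma(T,\Sym^a(\frb^*) \otimes K_b)[-a] \to \R\Gamma(T,\Sym^a(\frt^*) \otimes K_b)[-a]. \]
The cohomology modules of $\Sym^a(\frb^*) \otimes K_b$ have non-negative weights. So the first arrow is an equivalence, by Lemma \ref{lem:weights} and induction on the amplitude of $K_b$. The second is an equivalence because the kernel of $\Sym^a \frb^* \to \Sym^a \frt^*$ has positive weights. Finally, $T$ acts trivially on the cohomology of $\Sym^a(\frt^*) \otimes K_b$, so the last term is $\Sym^a(\frt^*) \otimes \R\Gamma(Y,\Omega^b)[-a]$. This proves both claims.
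\end{proof}

We next describe a class of schemes to which the proposition applies.

\begin{definition}
A smooth proper $R$-scheme $Y$ is \emph{diagonal} if every geometric fibre $Y_s$ satisfies $H^j(Y_s,\Omega^i) = 0$ for $i \neq j$.
\end{definition}

If $Y$ is diagonal, then $\R\Gamma(Y,\Omega^i)$ is a perfect complex whose fibres are all concentrated in degree $i$. It is therefore a finite projective module placed in degree $i$, and this module commutes with arbitrary base change. Products of diagonal schemes are diagonal, by the K\"unneth formula. Flag varieties are diagonal \cite[II.6.18]{Jantzen}.

\begin{corollary}
\label{cor:pure}
If $Y$ is a diagonal $R$-scheme with an action of $B$, then $[Y/B]$ is pure.
\end{corollary}
\begin{proof}
The graded pieces in Proposition \ref{prop:borel} (2) are concentrated in degree $a+b=i$. So we only have to check that $T$ acts trivially on $M = H^b(Y,\Omega^b)$. The weight spaces of $M$ are finite projective and commute with base change, so we may assume that $R$ is an algebraically closed field $k$. The Hodge--de Rham spectral sequence of $Y$ is concentrated on the diagonal, and gives a $T(k)$-equivariant isomorphism $M \simeq H^{2b}_\dR(Y/k)$.

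In characteristic $0$, a connected group acts trivially on de Rham cohomology, and we are done. In characteristic $p$, the conjugate spectral sequence is also concentrated on the diagonal. It identifies $H^{2b}_\dR(Y/k)$ equivariantly with the Frobenius twist of $M$. Hence the set $\Sigma$ of weights of $M$ satisfies $\Sigma = p\Sigma$. Each weight is then divisible by all powers of $p$, and so is zero.
\end{proof}

\section{Decompositions}
\label{sec:decomp}

Let $G$ be a reductive group scheme over $R$. Both of our theorems use the following cover.

\begin{construction}
\label{cons:flag}
Let $\Fl_G$ be the product of $G/G^0$ with the scheme of Borel subgroups of $G^0$ \cite[XXII, 5.8.3]{SGA3}. The group $G$ acts by translation on the first factor and by conjugation on the second. The scheme $\Fl_G$ is smooth and proper, and its geometric fibres are non-empty disjoint unions of flag varieties. In particular, it is diagonal.

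After a faithfully flat \'etale extension of $R$, the group $G^0$ is split. If $B \subset G^0$ is then a Borel subgroup as in \S \ref{sec:borel}, we have $\Fl_G \simeq G/B$, and so
\[ [(Y \times \Fl_G)/G] \simeq [Y/B] \]
for every $G$-scheme $Y$.
\end{construction}

\subsection{Arbitrary base rings}
\label{ss:integral}

The case $X = \Spec(R)$ of the next result is the statement about $BG$ in the introduction.

\begin{theorem}
\label{thm:main}
Let $X$ be a diagonal $R$-scheme with an action of $G$. Then $[X/G]$ has a canonical Hodge decomposition. The resulting ring isomorphism
\[ H^*_\dR([X/G]/R) \simeq \bigoplus_{i \geq 0} H^{*-i}([X/G],\Omega^i) \]
is functorial in $(R,G,X)$.
\end{theorem}
\begin{proof}
Let $Z$ be any diagonal $G$-scheme with non-empty fibres. We claim that the smooth surjection
\[ c_Z: [(X \times Z \times \Fl_G)/G] \to [X/G] \]
is a pure cover. The $n^{\mathrm{th}}$ term of its \v{C}ech nerve is $[(Y \times \Fl_G)/G]$, where $Y = X \times Z^{n+1} \times \Fl_G^n$ is diagonal. Purity can be checked after a faithfully flat extension of $R$. By Construction \ref{cons:flag}, we may thus assume that this term is $[Y/B]$, which is pure by Corollary \ref{cor:pure}. This proves the claim.

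We define the decomposition by applying Proposition \ref{prop:criterion} to $c_{\Spec(R)}$. Every $c_Z$ maps to $c_{\Spec(R)}$ over $[X/G]$, so every $c_Z$ gives the same decomposition.

For functoriality, consider a ring map $R \to R'$, a homomorphism $G' \to G_{R'}$ of reductive group schemes, and an equivariant map $X' \to X_{R'}$ with $X'$ diagonal. Regard $Z = (\Fl_G)_{R'}$ as a $G'$-scheme. Then the pure cover $c_Z$ of $[X'/G']$ maps to the pure cover $c_{\Spec(R)}$ of $[X/G]$. We conclude by the naturality in Proposition \ref{prop:criterion}.
\end{proof}

Pulling back along a classifying map gives a Chern--Weil homomorphism over any ring, defined on all of the cohomology of $G$:

\begin{corollary}
\label{cor:cw}
Let $S$ be a smooth $R$-scheme with a $G$-torsor. The characteristic class maps $H^a(G,\Sym^i \frg^*) \to H^{a+i}(S,\Omega^i)$ lift to maps
\[ H^a(G,\Sym^i \frg^*) \to H^{a+2i}(S,\Omega^{\geq i}) \]
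which are compatible with products, pullback and extension of the structure group. In particular, all characteristic classes are permanent cycles in the Hodge--de Rham spectral sequence of $S$. \qed
\end{corollary}

\begin{example}
Let $G$ be connected and reductive over an algebraically closed field, and let $H \subset G$ be a subgroup scheme containing a Borel subgroup. We do not assume that $H$ is reduced. Then $G/H$ is smooth and projective, and a maximal torus acts on it with finitely many fixed points. Its integral Chow motive is therefore a sum of Tate motives \cite{Brosnan}. Chow correspondences act on Hodge cohomology \cite{CR}, so $G/H$ is diagonal. Theorem \ref{thm:main} now gives a Hodge decomposition for $BH = [(G/H)/G]$.
\end{example}

\begin{remark}
Degeneration over $\Z$ is not a formal consequence of degeneration over all fields. Consider the filtered complex with $\gr^0 = \Z/p^2$ and $\gr^1 = \Z/p^2[-1]$ whose boundary map is multiplication by $p$. Its spectral sequence does not degenerate, but it does so after derived base change to any field.
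\end{remark}

\subsection{Ordinary varieties}
\label{ss:ordinary}

From now on, $R = k$ is a perfect field of characteristic $p$. Write $Z\Omega^i$ and $B\Omega^i$ for the sheaves of closed and of locally exact forms, so that $B\Omega^0 = 0$. The inclusion $\iota$ and the $p^{-1}$-linear Cartier operator $C$ give exact sequences
\begin{equation}
\label{eq:cartier}\tag{***}
0 \to Z\Omega^i \xrightarrow{\ \iota\ } \Omega^i \xrightarrow{\ d\ } B\Omega^{i+1} \to 0, \qquad 0 \to B\Omega^i \to Z\Omega^i \xrightarrow{\ C\ } \Omega^i \to 0.
\end{equation}
Both $\iota$ and $C$ are multiplicative. On a smooth scheme, all these sheaves are coherent on the Frobenius twist. So they have no higher cohomology on affine schemes, and their cohomology on a stack commutes with extension of $k$.

The following definition is that of \cite[\S 7]{BK} and \cite{IR}, applied to stacks.

\begin{definition}
A stack $\calX$ over $k$ is \emph{ordinary} if $\R\Gamma(\calX,B\Omega^i) = 0$ for all $i$.
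\end{definition}

If $\calX$ is ordinary, then $\iota$ and $C$ both induce equivalences $\R\Gamma(\calX,Z\Omega^i) \to \R\Gamma(\calX,\Omega^i)$. The inclusion $\bigoplus_i Z\Omega^i[-i] \to \Omega^\bullet$ is a map of filtered commutative differential graded algebras. By Lemma \ref{lem:gr}, it gives a Hodge decomposition for $\calX$, which is natural for all maps between ordinary stacks. We need some permanence properties of this class.

\begin{lemma}
\label{lem:ordinary}
Let $\calX$ and $\calY$ be stacks over $k$.
\begin{enumerate}
\item If $\calX$ is pure, then it is ordinary.
\item If $\calX$ and $\calY$ are ordinary, then so is $\calX \times \calY$.
\item Suppose that a map $\calY \to \calX$ induces an equivalence on $\R\Gamma(-,\Omega^i)$ for all $i$. If $\calY$ is ordinary, then so is $\calX$.
\item Suppose that $\pi:\calY \to \calX$ is a $\G_m$-torsor. If $\calY$ is ordinary, then so is $\calX$.
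\end{enumerate}
\end{lemma}
\begin{proof}
We use \eqref{eq:cartier} throughout.
\begin{enumerate}
\item The conjugate and Hodge filtrations give maps
\[ \R\Gamma(\calX,\tau^{\leq i}\Omega^\bullet) \to \R\Gamma(\calX,\Omega^\bullet) \to \R\Gamma(\calX,\Omega^\bullet/\Omega^{\geq i+1}), \]
and the cone of the composite is $\R\Gamma(\calX,B\Omega^{i+1})[-i]$. By purity and the Cartier isomorphism, the $j^{\mathrm{th}}$ graded piece of either filtration on $\R\Gamma(\calX,\Omega^\bullet)$ is concentrated in degree $2j$. So the two outer terms lie in $D^{\leq 2i}(k)$. As in the proof of Proposition \ref{prop:criterion}, the cone of the first map and the fibre of the second lie in $D^{\geq 2i+2}(k)$. Both maps are thus bijective on cohomology in degrees $\leq 2i$, and their composite is an equivalence.

\item Consider the product map
\[ m_i: \bigoplus_{a+b=i} \R\Gamma(\calX,Z\Omega^a) \otimes_k \R\Gamma(\calY,Z\Omega^b) \to \R\Gamma(\calX \times \calY,Z\Omega^i). \]
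Both $\iota \circ m_i$ and $C \circ m_i$ are equivalences, by the K\"unneth formula for Hodge cohomology. Assume inductively that $\R\Gamma(\calX \times \calY,B\Omega^i) = 0$. Then $C$ is an equivalence on the target of $m_i$. Hence so are $m_i$ and $\iota$, and therefore $\R\Gamma(\calX \times \calY,B\Omega^{i+1}) = 0$.

\item If pullback is an equivalence for $B\Omega^i$, then it is one for $Z\Omega^i$ by the second sequence, and then for $B\Omega^{i+1}$ by the first. The claim follows by induction on $i$.

\item Since $\pi$ is affine, we have $\R\Gamma(\calY,B\Omega^i) \simeq \R\Gamma(\calX,\pi_* B\Omega^i)$. The action of $\G_m$ grades the complex $\pi_* \Omega^\bullet$. Let $\calF^i$ be the summand of weight $0$ in $\pi_* B\Omega^i$; then $\R\Gamma(\calX,\calF^i) = 0$. Over a smooth affine $V \to \calX$ on which the torsor has a coordinate $u$, the weight $0$ part of $\pi_*\Omega^\bullet$ is the direct sum of complexes $\Omega^\bullet_V \oplus (\Omega^{\bullet-1}_V \wedge d\log u)$. The coefficient of $d\log u$ does not depend on the choice of $u$. We obtain an exact sequence of sheaves over $\calX$
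\[ 0 \to B\Omega^i \to \calF^i \to B\Omega^{i-1} \to 0. \]
Thus $\R\Gamma(\calX,B\Omega^i) \simeq \R\Gamma(\calX,B\Omega^{i-1})[-1]$, which vanishes by induction on $i$. \qedhere
\end{enumerate}
\end{proof}

\begin{theorem}
\label{thm:ordinary}
Let $X$ be an ordinary smooth proper $k$-scheme with an action of a reductive group $G$. Then $[X/G]$ is ordinary. In particular, it has a canonical Hodge decomposition, and its Hodge--de Rham spectral sequence degenerates at $E_1$.
\end{theorem}
\begin{proof}
We may assume that $k$ is algebraically closed. Apply \eqref{eq:descent} to the cover $[(X \times \Fl_G)/G] \to [X/G]$ and the sheaves $B\Omega^i$. By Construction \ref{cons:flag}, it suffices to show that $[Y/B]$ is ordinary for $Y = X \times \Fl_G^n$ and all $n \geq 0$. The scheme $Y$ is ordinary by Lemma \ref{lem:ordinary} (1) and (2).

The map $Y \to [Y/T]$ is a composite of $\G_m$-torsors, so $[Y/T]$ is ordinary by Lemma \ref{lem:ordinary} (4). Next, $\iota \circ C^{-1}$ is a bijective $p$-linear endomorphism of $H^c(Y,\Omega^b)$ which commutes with $T(k)$. It carries the weight space of $\chi$ onto that of $p\chi$. The set $\Sigma$ of weights therefore satisfies $\Sigma = p\Sigma$, so $T$ acts trivially on $H^c(Y,\Omega^b)$. By Proposition \ref{prop:borel} (1) and Lemma \ref{lem:ordinary} (3), the stack $[Y/B]$ is ordinary.
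\end{proof}

Recall that the \'etale motivic complex $\Z/p(i)$ on smooth $k$-schemes is $\Omega^i_{\log}[-i]$.

\begin{corollary}
\label{cor:log}
Let $G$ be a reductive group over an algebraically closed field $k$ of characteristic $p$. The inclusions $\Omega^i_{\log} \subset \Omega^i$ induce isomorphisms
\[ H^n(BG,\Z/p(i)) \otimes_{\F_p} k \simeq H^{n-2i}(G,\Sym^i \frg^*). \]
In particular, the group $H^n(BG,\Z/p(i))$ is finite, and it vanishes for $n < 2i$.
\end{corollary}
\begin{proof}
Put $M^j = H^j(BG,\Omega^i)$. This space is finite dimensional, by \eqref{eq:descent} for the cover $BB \to BG$ and Proposition \ref{prop:borel} (2). By Theorem \ref{thm:ordinary}, the map $\iota$ identifies $H^j(BG,Z\Omega^i)$ with $M^j$, and $C$ becomes a bijective $p^{-1}$-linear endomorphism of $M^j$. Since $k$ is algebraically closed, $1-C$ is surjective on $M^j$, and its kernel is an $\F_p$-form of $M^j$. The exact sequence of \'etale sheaves
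\[ 0 \to \Omega^i_{\log} \to Z\Omega^i \xrightarrow{\ \iota - C\ } \Omega^i \to 0 \]
from \cite[0.2.4]{Illusie} identifies this kernel with $H^j(BG,\Omega^i_{\log})$. Now take $j = n-i$.
\end{proof}

In Theorem \ref{thm:ordinary}, it would not be enough to assume that the spectral sequence of $X$ degenerates:

\begin{example}
\label{ex:supersingular}
Let $p=3$, let $E$ be the supersingular elliptic curve $y^2 = x^3-x$, and let $G = \Z/3$ act by $x \mapsto x+1$. The de Rham complex of $E$ is equivariantly quasi-isomorphic to $\calO(\infty) \to \Omega^1(2\infty)$. So $H^1_\dR(E/k)$ has the basis $dx/y$, $x\,dx/y$, and its space of invariants is one dimensional. The fixed point $\infty$ gives a section of $[E/G] \to BG$, whence
\[ H^1_\dR([E/G]/k) \simeq H^1(G,k) \oplus H^1_\dR(E/k)^G \quad \text{and} \quad H^1([E/G],\calO) \simeq H^1(G,k) \oplus H^1(E,\calO)^G. \]
Both spaces have dimension $2$, while $H^0([E/G],\Omega^1)$ has dimension $1$. Hence the Hodge--de Rham spectral sequence of $[E/G]$ does not degenerate.
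\end{example}

Our argument needs a presentation of the stack as a quotient of a diagonal or ordinary scheme. It therefore leaves the following case untouched.

\begin{question}
\label{ques:bun}
Let $G$ be a connected reductive group over $k$. Is the moduli stack of $G$-bundles on an ordinary smooth projective curve ordinary, in the sense that its cohomology with coefficients in each $B\Omega^i$ vanishes?
\end{question}

\end{document}
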